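# Sharp global well-posedness of the periodic KdV equation driven by space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KdV equation on the circle with additive space-time white noise is globally well-posed for every initial datum in $H^s$, $-1\le s<-\frac12$. Both ends of this range are sharp. For $L^2$ data, the law of the solution has a density with respect to white noise, and this density obeys the same $L^p$ bounds as for the linear equation. The main ingredient is a deterministic theorem: at every point of $H^{-1}$, the differential of the sequence of KdV frequencies maps $L^1$ to $\ell^2$.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. Function spaces are over $\mathbb T$ and real unless we complexify them. We write $m(q)=\int q$, and a subscript $0$ on a space means $m(q)=0$. Consider

$$dq=X(q)\,dt+\phi\,dW,\qquad X(q)=-q'''+6qq',\qquad q(0)=q_0. \tag{1.1}$$

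Here $W$ is a cylindrical Wiener process on $L^2$, relative to a filtration satisfying the usual conditions, and $\phi$ is any bounded operator on $L^2$. Space-time white noise is the case $\phi=\sigma\,\mathrm{Id}$, $\sigma>0$. Up to rescaling, this is the equation studied by Oh [Oh1].

### 1.1. Previous results

Deterministic KdV is globally well-posed in $H^{-1}$, by Kappeler–Topalov [KT] (see also Killip–Vişan [KV]). It is ill-posed below $H^{-1}$, by Molinet [Mol]. Much less is known for (1.1).

- De Bouard, Debussche and Tsutsumi [DDT] proved local well-posedness when $\phi$ is Hilbert–Schmidt from $L^2$ to $H^s$, $s>-\frac12$. They proved global well-posedness in $L^2$ when $\phi$ is Hilbert–Schmidt on $L^2$. Unconditional well-posedness for the latter class of noises is treated in [GOSW]. These hypotheses exclude white noise.
- Oh [Oh1] proved *local* well-posedness with white noise, in Fourier–Besov spaces $\widehat b^s_{p,\infty}$ with $s=-\frac12+$, $p=2+$ and $sp<-1$.
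- Oh, Quastel and Sosoe [OQS] obtained global solutions when the datum is itself a white noise (possibly zero), or a nondegenerate white noise plus an $L^2$ function. They raise the problem of general deterministic data.

To my knowledge, global existence with white noise was open even for smooth nonconstant deterministic data. Well-posedness was not known in any $H^s$, even locally in time.

The main obstacle is stability. Below $H^{-1/2}$ the KdV flow is not uniformly continuous on bounded sets [CCT], and forcing destroys the conservation laws behind [KT, KV]. For comparison, Shan [Sh] recently constructed $H^{-1}$ trajectories of the deterministic damped and forced equation by compactness, without uniqueness.

### 1.2. Results

Since $q^2$ is undefined on $H^{-1}$, we must say what a solution is. Call a $C^2$ function $F$ on $H^{-1}$ an *observable* if $q\mapsto DF(q)X(q)$ extends continuously from $C^\infty$ to $H^{-1}$. Denote the extension by $XF$. For an orthonormal basis $(e_k)$ of $L^2$, put

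$$L_\phi F(q)=\tfrac12\sum_k D^2F(q)(\phi e_k,\phi e_k).$$

The sum converges because the inclusion $L^2\subset H^{-1}$ is Hilbert–Schmidt.

**Definition.** A *solution* of (1.1) is a continuous adapted $H^{-1}$-valued process with $q(0)=q_0$ such that, for every observable $F$,

$$F(q(t))=F(q_0)+\int_0^t (XF+L_\phi F)(q)\,dr+\int_0^t DF(q)\phi\,dW. \tag{1.2}$$

By Itô's formula, a classical solution (one with continuous $H^3$ paths) is a solution in this sense. Part (ii) below shows that our solutions are exactly the limits of classical ones, which is the notion used in [KT, KV].

Write $\phi_j\to\phi$ if $\sup_j\|\phi_j\|_{L^2\to L^2}<\infty$ and $\|\phi_j-\phi\|_{HS(L^2,H^{-1})}\to0$. Fourier truncations and mollifications of $\phi$ converge in this sense.

**Theorem A (global well-posedness).** *Let $-1\le s<-\frac12$, let $q_0\in H^s$, and let $\phi$ be bounded on $L^2$.*

*(i) Equation (1.1) has a solution with paths in $C([0,\infty);H^s)$. Any two solutions are indistinguishable.*

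*(ii) If $q_0^j\to q_0$ in $H^s$ and $\phi_j\to\phi$, the corresponding solutions converge in probability in $C([0,T];H^s)$ for every $T$.*

*(iii) The solutions form a Feller Markov process on $H^s$. They are the limits of the splitting scheme that alternates increments of $\phi W$ with the KdV flow.*

Classical solutions exist globally for smooth data and noise (see, for example, the appendix of [GMR]), though our proofs do not use this. Oh's local solution is constructed as a limit of solutions with truncated data and noise. By (ii), our solution extends it to all times.

Let $\mu_v$ be the law of $W(v)$, that is, spatial white noise of variance $v$.

**Theorem B (relaxation to white noise).** *Let $\phi=\sigma\,\mathrm{Id}$, $q_0\in L^2$ and $t>0$. The law of $q(t)$ has a density $f_t$ with respect to $\mu_{\sigma^2t}$, and*

$$\|f_t\|_{L^p(\mu_{\sigma^2t})}\le\exp\Big(\frac{(p-1)\|q_0\|_{L^2}^2}{2\sigma^2t}\Big),\qquad 1<p<\infty.$$

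*Consequently $|\mathbb P(q(t)\in B)-\mu_{\sigma^2t}(B)|\le\|q_0\|_{L^2}/(2\sigma\sqrt t)$ for every Borel set $B$.*

In particular $q(t)\notin H^{-1/2}$ almost surely, so the upper limit in Theorem A is sharp. The lower limit is sharp as well.

**Theorem C (ill-posedness below $H^{-1}$).** *Let $\phi$ be bounded on $L^2$. There is a sequence of smooth data, convergent in $H^s$ for every $s<-1$, whose solutions have first Fourier coefficients that are not tight in $C([0,T];\mathbb C)$ for any $T>0$.*

### 1.3. The method

In Birkhoff coordinates, KdV reads $\dot z_n=i\omega_nz_n$. On $H^{-1}$ the nonlinear frequency shifts $\omega_n-(2\pi n)^3$ may be almost as large as $n$, and arbitrarily close data may have unboundedly different frequencies. We show that perturbations in $L^1$ directions behave much better.

**Theorem D.** *The formula $G(q)f=(D\omega_n(q)f)_{n\ge1}$ defines a real analytic map $G:H_0^{-1}\to\mathcal L(L_0^1,\ell^2)$.*

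Kappeler and Molnar [KM] proved that the frequency shifts are analytic on $H^{-1}_0$ with values in weighted spaces that lose a factor $n$. Theorem D has no such loss.

A bounded operator from $L^1$ to a Hilbert space is Hilbert–Schmidt on $L^2$. Hence the *increments* $\omega_n(q(t))-\omega_n(q_0)$ form an $\ell^2$-valued Itô process with locally Lipschitz coefficients. We adjoin them as extra unknowns, and a Gronwall argument then closes.

Several ingredients come from earlier work. Itô calculus in Birkhoff coordinates was used, for smooth noise and with viscosity, by Kuksin and Piatnitski [KuP]. Our a priori bound uses the determinant of [KVZ], as suggested in [OQS], and the equicontinuity idea of [KV]. The splitting scheme appears as a heuristic in [OQS]. The proof of Theorem D uses the slit domain of Marchenko and Ostrovskii [MO], which Korotyaev and Kuksin [KK] used to study the KdV Hamiltonian.

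## 2. Known facts

**(F1) Birkhoff coordinates** ([KP, KMT]; see [KM, Theorem 1.1 and §2]). There is a real analytic diffeomorphism $z:H_0^{-1}\to\ell^2(\mathbb N;\mathbb C)$, with inverse $\Psi$, which we normalize by

$$z(0)=0,\qquad Dz_n(0)f=\widehat f(n)/(\sqrt{2\pi}\,n).$$

For integers $k\ge0$, it restricts to a real analytic diffeomorphism of $H_0^k$ onto $\{z:(n^{k+1}z_n)\in\ell^2\}$. The Hamiltonian $H=\int(\frac12q'^2+q^3)$ is an analytic function of the actions $I_n=n|z_n|^2$. Smooth mean-zero KdV solutions satisfy $\dot z_n=i\omega_nz_n$, where $\omega_n=\partial H/\partial I_n$. Translation by $x$ multiplies $z_n$ by $e^{2\pi inx}$. Each $\omega_n$ extends real analytically to $H_0^{-1}$.

We extend $z$, $\omega_n$ and $G$ to $H^{-1}$ through the projection $q\mapsto q-m(q)$. Then $m,\omega_n,z_n$ are observables, and

$$Xm=0,\qquad X\omega_n=0,\qquad Xz_n=i(\omega_n+12\pi nm)z_n. \tag{2.1}$$

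**(F2) The flow.** The smooth KdV flow extends to a jointly continuous group $S(t)$ on $H^{-1}$ [KT]. It preserves every $\mu_v$ [QV, Oh2]. (The mean-zero statement implies this one, because the mean only generates a translation.)

**(F3) The discriminant** ([KMT]; [KM, §2]). For $q\in H_0^{-1}$, let $\Delta(\lambda,q)$ be half the trace of the monodromy matrix of $-y''+qy=\lambda y$. The zeros of $\partial_\lambda\Delta$ are real and simple. In increasing order, they satisfy $\lambda_k^\bullet=k^2\pi^2+o(k)$ and $(-1)^k\Delta(\lambda_k^\bullet)\ge1$. Define $h_k\ge0$ and $b_k$ by

$$\cosh h_k=(-1)^k\Delta(\lambda_k^\bullet),\qquad b_k=h_k^2.$$

The $k$-th spectral gap $(\lambda_k^-,\lambda_k^+)$ is empty if and only if $h_k=0$, and

$$I_k=\frac2\pi\int_{\lambda_k^-}^{\lambda_k^+}\operatorname{arccosh}|\Delta|\,d\lambda. \tag{2.2}$$

**(F4) The quasimomentum** [MO, KP, KK]. Suppose $q\in H^{-1}_0$ has finitely many open gaps. A branch $p(\lambda)$ of $\arccos\Delta$ maps the upper half-plane conformally onto the first quadrant minus the slits $[k\pi,k\pi+ih_k]$. It is continuous up to $\mathbb R$. It is imaginary below the spectrum, real on the spectrum, and equal to $k\pi+i\operatorname{arccosh}|\Delta|$ on the $k$-th gap. Near infinity it has the convergent expansion

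$$p(\lambda)=\lambda^{1/2}-\tfrac18\|q\|_{L^2}^2\lambda^{-3/2}-\tfrac1{16}H\lambda^{-5/2}+O(\lambda^{-7/2}). \tag{2.3}$$

**(F5) The perturbation determinant** [KVZ, §2]. Put $\|q\|_{s,\kappa}^2=\sum_n(\kappa^2+n^2)^s|\widehat q(n)|^2$ and

$$A_\kappa(q)=(\kappa^2-\partial^2)^{-1/2}q(\kappa^2-\partial^2)^{-1/2},\qquad |q|_\kappa=\|A_\kappa(q)\|_{HS}.$$

Uniformly in $\kappa\ge2$, we have $\kappa|q|_\kappa^2\asymp\|q\|_{-1,\kappa}^2$. The function

$$\alpha_\kappa(q)=\operatorname{tr}\big(A_\kappa(q)-\log(1+A_\kappa(q))\big)$$

is analytic on $\{|q|_\kappa<1\}$. It satisfies $D\alpha_\kappa(q)X(q)=0$ for small smooth $q$, and hence, by analyticity along rays, for all smooth $q$ in that ball.

We also use Itô's formula for $C^2$ functions on a Hilbert space [BNVW], and the fact that a locally bounded map with analytic components is analytic [KP, Appendix A].

## 3. The frequencies: proof of Theorem D

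We factor the frequency map through $b=(b_k)$. The derivative of $q\mapsto b$ in an $L^1$ direction gains a factor $k$. The derivative of $b\mapsto\omega$ loses exactly that factor.

### 3.1. The slit heights

**Lemma 3.1.** *Every $q_*\in H_0^{-1}$ has a complex neighbourhood on which $b$ extends analytically with values in $\ell^2$, and on which*

$$\|(k\,Db_k(q)f)_k\|_{\ell^2}\le C\|f\|_{L^1},\qquad f\in L_0^1.$$

*Proof.* Write $q=r'$ with $r\in L_0^2$ complex. Constants depend on a bound for $\|r\|_{L^2}$. In the variables $(y,y'-ry)$ of [SS], the eigenvalue equation is a first-order system with integrable coefficient matrix

$$\begin{pmatrix}r&1\\-\lambda-r^2&-r\end{pmatrix}.$$

Let $M(x,\lambda)$ be its transfer matrix from $x$ to $x+1$. It is entire in $(\lambda,r)$ and bounded on bounded sets, uniformly in $x$. We have $\Delta=\frac12\operatorname{tr}M$ and

$$D_q\Delta(\lambda,q)f=\tfrac12\int_0^1M_{12}(x,\lambda)f(x)\,dx,\qquad f\in L_0^1. \tag{3.1}$$

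For smooth $q$ and $f$ this is variation of constants. The general case follows by continuity.

*Step 1: high-energy estimate.* Put $\lambda=\kappa^2$ and divide the second variable by $\kappa$. The new transfer matrix $\widetilde M(x,\kappa)$ satisfies $\widetilde M_{12}=\kappa M_{12}$. The new coefficient matrix is

$$\kappa J+rZ-\frac{r^2}{\kappa}\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$

Set $\varepsilon_k(x,q)=\sup_{|\kappa-k\pi|\le3}\|\widetilde M(x,\kappa)-e^{\kappa J}\|$. We claim that

$$\sup_x\sum_{k\ge1}\varepsilon_k(x,q)^2\le C. \tag{3.2}$$

By translation, take $x=0$. Since $|\operatorname{Im}\kappa|\le3$, Duhamel's formula and Gronwall's inequality show that deleting the $r^2/\kappa$ term changes $\widetilde M$ by $O(1/k)$. Since $ZJ=-JZ$, the $j$-th term ($j\geq1$) of the remaining Dyson series is

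$$\int_{0<x_1<\dots<x_j<1}e^{\kappa(1-2x_j+2x_{j-1}-\cdots)J}\prod_i r(x_i)\,dx\;Z^j=\int_{-1}^1e^{\kappa\xi J}g_j(\xi)\,d\xi\;Z^j.$$

Here we changed variables from $x_j$ to $\xi$. Minkowski's inequality in the other variables gives $\|g_j\|_{L^2}\le\|r\|_{L^2}^j/(j-1)!$.

For any $g\in L^2(-1,1)$,

$$\sum_k\sup_{|w|\le3}\Big|\int_{-1}^1e^{\pm i(k\pi+w)\xi}g(\xi)\,d\xi\Big|^2\le C\|g\|_{L^2}^2.$$

To see this, expand $e^{\pm iw\xi}$ in its power series and apply Bessel's inequality to each term. Summing over $j$ proves (3.2).

*Step 2: critical points.* Cauchy's estimate in $q$ gives $\varepsilon_k(0,q)\le\varepsilon_k(0,q_*)+C\|q-q_*\|_{H^{-1}}$. Thus $\varepsilon_k(0,q)$ is as small as we wish for $k>k_0$ and $q$ near $q_*$. On the disc $|\kappa-k\pi|\le2$ we have

$$|\partial_\kappa[\Delta(\kappa^2)]+\sin\kappa|\le\varepsilon_k(0,q),\qquad|\sin\kappa|\ge c|\kappa-k\pi|.$$

By Rouché's theorem, $\partial_\kappa[\Delta(\kappa^2)]$ has exactly one zero $\kappa_k(q)$ in this disc. It is analytic in $q$, and $|\kappa_k-k\pi|\le C\varepsilon_k(0,q)<1$.

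The discs cover a real half-line. So for real $q$, the numbers $\kappa_k^2$, $k>k_0$, are consecutive critical points of $\Delta$. The asymptotics in (F3) force $\kappa_k^2=\lambda_k^\bullet$. The remaining $k_0$ critical points extend analytically by the implicit function theorem.

*Step 3: conclusion.* Let $a_k=(-1)^k\Delta(\lambda_k^\bullet)-1$. For $k>k_0$ we have $|a_k|\le C\varepsilon_k(0,q)$. Because $\lambda_k^\bullet$ is critical, $Da_k=(-1)^kD_q\Delta(\lambda_k^\bullet,q)$. Also $|\widetilde M_{12}(x,\kappa_k)|\le|\sin\kappa_k|+\varepsilon_k(x,q)$. Hence (3.1) gives

$$k|Da_k(q)f|\le C\int_0^1\big(\varepsilon_k(0,q)+\varepsilon_k(x,q)\big)|f(x)|\,dx\qquad(k>k_0).$$

For $k\le k_0$, (3.1) gives $|Da_k(q)f|\le C\|f\|_{L^1}$. Minkowski's inequality and (3.2) now prove the lemma with $a$ in place of $b$.

Finally, $b_k=\operatorname{arccosh}^2(1+a_k)$. This function of $a_k$ is analytic near $[0,\infty)$ and vanishes at $0$, so the lemma follows. ∎

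### 3.2. An electrostatic problem

We will show that $\omega_n/8$ is the potential of the $n$-th slit, when the slits are uncharged conductors in the external potential $\operatorname{Re}p^3$. We first solve for the induced charge densities.

Let $d\nu=du/(\pi\sqrt{1-u^2})$ on $[-1,1]$. Let $E$ be the space of even mean-zero functions in $L^2(\nu)$. Define $\Lambda T_j=jT_j$ on the Chebyshev polynomials $T_j$. We use the classical identities

$$\int\log|u-v|\,\rho(v)\,d\nu(v)=-\Lambda^{-1}\rho(u)\quad(\rho\in E),\qquad\|\Lambda g\|_{L^2(\nu)}=\|\sqrt{1-u^2}\,g'\|_{L^2(\nu)}. \tag{3.3}$$

Put $Y=\ell^2(\mathbb N;E)$ and $Y_-=\{\rho:(\rho_k/k)_k\in Y\}$.

Let $b\in\ell^2$ be complex, with $\operatorname{dist}(b_k,[0,\infty))<1$ for all $k$. Its square roots $h_k$ then satisfy $|\operatorname{Im}h_k|<1$. With $d=h_nu-h_kv$, define

$$K_{nk}(u,v)=\frac{\mathbf 1_{n\ne k}}2\log\Big(1+\frac{d^2}{\pi^2(n-k)^2}\Big)-\frac12\log\Big(1+\frac{d^2}{\pi^2(n+k)^2}\Big),$$

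$$(K\rho)_n(u)=\sum_k\int K_{nk}(u,v)\rho_k(v)\,d\nu(v).$$

The integral operator $K_{nk}$ maps $E$ to even functions. On $E$ it is unchanged when $h_n$ or $h_k$ changes sign. It is therefore analytic in $(b_n,b_k)$.

The meaning of $K$ is as follows. Suppose that $b\ge0$, and that $\rho$ is real, finitely supported, and vanishes at the indices with $h_k=0$. Define

$$V(p)=\sum_k\int\log\Big|\frac{p-k\pi-ih_kv}{p+k\pi-ih_kv}\Big|\rho_k(v)\,d\nu(v).$$

Then $-V$ is the Green potential, in the right half-plane, of the charges $\rho_k\,d\nu$ placed on the slits $[k\pi-ih_k,k\pi+ih_k]$. It is continuous on $\mathbb C$, since the logarithms depend continuously on $p$ in $L^2(\nu)$. Each $\rho_k$ has mean zero, so (3.3) gives

$$V(n\pi+ih_nu)=-\Lambda^{-1}\rho_n(u)+(K\rho)_n(u)\qquad(h_n>0). \tag{3.4}$$

**Lemma 3.2.** *Every nonnegative $b_*\in\ell^2$ has a complex neighbourhood on which*

$$\rho=\Lambda K(b)\rho-3\pi(nb_nT_2)_n \tag{3.5}$$

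*has a unique solution $\rho(b)\in Y_-$. On this neighbourhood the functions*

$$\Omega_n(b)=-12\pi nb_n+8\int(K(b)\rho(b))_n\,d\nu$$

*are analytic and satisfy*

$$|\Omega_n(b)|\le Cn,\qquad\|(D\Omega_n(b)\beta)_n\|_{\ell^2}\le C\|(k\beta_k)_k\|_{\ell^2}.$$

*Proof. Step 1: kernel bounds.* Write

$$K_{nk}=\frac12\int_{(n+k)^{-2}}^{(n-k)^{-2}}\frac{d^2}{\pi^2+a\,d^2}\,\mathrm da,$$

with upper limit $0$ when $n=k$. The denominator has real part at least $\pi^2-4$. Therefore

$$|K_{nk}|+|\partial_uK_{nk}|\le C(|b_n|+|b_k|)w_{nk},\qquad w_{nk}=\frac{nk}{(n+k)^2\langle n-k\rangle^2}, \tag{3.6}$$

where $\langle j\rangle=1+|j|$. By (3.3), the same bound holds for the Hilbert–Schmidt norms of $K_{nk}$ and $\Lambda K_{nk}$.

Both $w_{nk}$ and $(k/n)w_{nk}$ are at most $\langle n-k\rangle^{-2}$. By Young's inequality, $K$ and $\Lambda K$ are bounded in the norms of both $Y$ and $Y_-$, and they are analytic in $b$.

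Moreover, $\Lambda K$ is compact on both spaces, because its truncations to $n,k\le N$ converge in norm. Indeed, in every omitted block, either $|n-k|\ge N/2$, or $n,k>N/2$ and so $b_n,b_k$ are small.

Near $b_*$, Cauchy's estimate bounds the derivatives of $K_{nk}$ and $\Lambda K_{nk}$ in the direction $\beta$ by $C(|\beta_n|+|\beta_k|)w_{nk}$. Since $kw_{nk}\le\min(n,k)\langle n-k\rangle^{-2}$, we obtain

$$\|DK[\beta]\rho\|_{\ell^2(L^2(\nu))}+\|\Lambda DK[\beta]\rho\|_Y\le C\sup_k|k\beta_k|\,\|\rho\|_{Y_-}. \tag{3.7}$$

*Step 2: invertibility.* Suppose $\rho=\Lambda K(b_*)\rho$ with $\rho\in Y$. We may take $\rho$ real. If $h_n=0$, then $(K\rho)_n$ is constant, so $\rho_n=0$.

The continuous quadratic form

$$\mathcal E(\rho)=\sum_n\langle\rho_n,\Lambda^{-1}\rho_n-(K\rho)_n\rangle_{L^2(\nu)}$$

on $Y$ vanishes at $\rho$. Let $\rho^N$ be the truncation of $\rho$ to $n\le N$, and let $V_N$ be its potential. By (3.4), $\mathcal E(\rho^N)$ is the Green energy of the corresponding charge. Thus

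$$\frac1{2\pi}\int_{\operatorname{Re}p>0}|\nabla V_N|^2=\mathcal E(\rho^N)\longrightarrow0.$$

So the Laplacian of $V_N$ tends to zero as a distribution on the right half-plane. Near the $n$-th slit, this Laplacian equals $2\pi$ times the charge $\rho_n\,d\nu$, for every $N\ge n$. Hence $\rho=0$.

By the Fredholm alternative, $1-\Lambda K(b_*)$ is invertible on $Y$. On $Y_-$ it is Fredholm of index zero, and its range contains the dense subspace $Y$. It is therefore invertible there too. Both inverses persist for $b$ near $b_*$, and they agree on $Y$.

Thus $\rho(b)$ is bounded and analytic in $Y_-$. It follows that $\Omega_n$ is analytic and $|\Omega_n|\le Cn$.

*Step 3: the derivative.* Differentiating (3.5) gives

$$D\rho[\beta]=(1-\Lambda K)^{-1}\big(\Lambda DK[\beta]\rho-3\pi(n\beta_nT_2)_n\big).$$

By (3.7) and invertibility on $Y$, we get $\|D\rho[\beta]\|_Y\le C\|(k\beta_k)\|_{\ell^2}$. Finally,

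$$D\Omega_n\beta=-12\pi n\beta_n+8\int\big(DK[\beta]\rho+K\,D\rho[\beta]\big)_n\,d\nu,$$

and each term has the required $\ell^2$ bound. ∎

### 3.3. Identification of the frequencies

**Lemma 3.3.** *For $q\in H_0^{-1}$, we have $\omega_n(q)=(2\pi n)^3+\Omega_n(b(q))$.*

*Proof.* The argument is a form of Riemann's bilinear relation. By (F1) and continuity, we may assume that exactly the first $N$ gaps are open, with $N\ge n$. Let $\rho=\rho(b(q))$. It is real, and $\rho_k=0$ for $k>N$. Using principal logarithms, define

$$Q(p)=p^3+\sum_{k\le N}\int\Big[\log\Big(1-\frac{ih_kv}{p-k\pi}\Big)-\log\Big(1-\frac{ih_kv}{p+k\pi}\Big)\Big]\rho_k(v)\,d\nu(v).$$

This function is analytic off the slits through $\pm k\pi$ and bounded on bounded sets. It equals $p^3+O(1/p)$ at infinity. Since each $\rho_k$ is even, $Q$ is real on the real axis and imaginary on the imaginary axis.

We have $\operatorname{Re}Q=\operatorname{Re}p^3+V$. On the $k$-th slit, $\operatorname{Re}p^3=(k\pi)^3-3\pi kb_ku^2$. By (3.4) and (3.5), on that slit

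$$V=\tfrac{3\pi}2kb_k(2u^2-1)+\int(K\rho)_k\,d\nu.$$

Thus $\operatorname{Re}Q$ is constant on the $k$-th slit, with value $Q_k=(k\pi)^3+\Omega_k/8$.

Now vary $I_n$, keeping the other actions and the arguments of $z_1,\dots,z_N$ fixed. A dot denotes $\partial/\partial I_n$ at fixed $\lambda$. Then $\dot p=-\dot\Delta/\sin p$.

At the finitely many simple zeros of $\Delta^2-1$, the function $\dot p$ has at most inverse square root singularities. At a double zero it is bounded: the corresponding gap stays closed, so $\dot\Delta$ vanishes there.

The expansion (2.3) may be differentiated in $I_n$. Indeed,

$$\partial_\lambda p=\frac{\prod_{k\le N}(\lambda-\lambda_k^\bullet)}{2\big((\lambda-\lambda_0)\prod_{k\le N}(\lambda-\lambda_k^-)(\lambda-\lambda_k^+)\big)^{1/2}},$$

where $\lambda_0$ is the bottom of the spectrum. All the points appearing here are simple zeros of $\Delta^2-1$ or of $\partial_\lambda\Delta$, so they are analytic in $I_n$.

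Consequently $\mathcal F(\lambda)=Q(p(\lambda))\dot p(\lambda)$ is analytic in the upper half-plane, and

$$\mathcal F(\lambda)=c-\frac{\omega_n}{16\lambda}+O(\lambda^{-2}),\qquad c\in\mathbb R.$$

On the spectrum both factors of $\mathcal F$ are real. Below the spectrum both are imaginary. On the $k$-th gap, $\dot p$ is imaginary, so $\operatorname{Im}\mathcal F=Q_k\operatorname{Im}\dot p$. Cauchy's theorem on large half-discs gives

$$\frac{\pi\omega_n}{16}=\int_{\mathbb R}\operatorname{Im}\mathcal F(\lambda+i0)\,d\lambda=\sum_{k\le N}Q_k\,\frac\pi2\,\dot I_k=\frac\pi2Q_n.$$

In the second equality we differentiated (2.2), whose integrand vanishes at the endpoints. Thus $\omega_n=8Q_n$. ∎

*Proof of Theorem D.* By Lemmas 3.1–3.3, $G(q)=D\Omega(b(q))Db(q)$ is bounded in $\mathcal L(L_0^1,\ell^2)$ on a complex neighbourhood of each real point. Each function $q\mapsto D\omega_n(q)f$ is analytic there. Hence $G$ is analytic. ∎

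## 4. Proof of Theorem A

### 4.1. Splitting and an a priori bound

For $\delta>0$, the *$\delta$-process* with data $(q_0,\phi)$ is defined by $q(0)=q_0$ and

$$q(t)=q(k\delta)+\phi\big(W(t)-W(k\delta)\big)\quad(k\delta\le t<(k+1)\delta),$$

$$q(k\delta)=S(\delta)q(k\delta-)\quad(k\ge1).$$

It is defined for all time, adapted, and càdlàg in $H^{-1}$. By a *$0$-process* we mean any solution of (1.1).

For an observable $F$, density of smooth functions gives $F(S(\delta)q)-F(q)=\int_0^\delta XF(S(r)q)\,dr$. Thus a $\delta$-process with $\delta>0$ satisfies (1.2) with $\int_0^tXF(q)\,dr$ replaced by

$$\sum_{0<k\delta\le t}\int_0^\delta XF\big(S(r)q(k\delta-)\big)\,dr. \tag{4.1}$$

**Lemma 4.1.** *Let $-1\le s<-\frac12$ and $\kappa\ge2$. Every $\delta$-process, $\delta\ge0$, satisfies*

$$\mathbb E\sup_{t\le T}\min\big(\|q(t)\|_{s,\kappa}^2,1\big)\le C_s\big(\|q_0\|_{s,\kappa}^2+T\|\phi\|^2\kappa^{1+2s}\big). \tag{4.2}$$

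*Suppose that $q_0$ ranges over a compact subset of $H^s$ and that $\|\phi\|$ stays bounded. Then for any $T,\varepsilon>0$ there is a compact set $\mathcal C\subset H^s$ such that each of these processes stays in $\mathcal C$ on $[0,T]$ with probability at least $1-\varepsilon$.*

*Proof.* For $|q|_\kappa\le\frac12$, the definition of $\alpha_\kappa$ gives

$$\tfrac13|q|_\kappa^2\le\alpha_\kappa(q)\le|q|_\kappa^2,\qquad|D\alpha_\kappa(q)f|\le2|q|_\kappa|f|_\kappa,\qquad|D^2\alpha_\kappa(q)(f,f)|\le4|f|_\kappa^2.$$

Choose a smooth nondecreasing $\chi$ with $\chi(x)=x$ for $x\le\frac1{20}$ and $\chi$ constant on $[\frac1{13},\infty)$. Let $F=\chi(\alpha_\kappa)$ on $\{|q|_\kappa<\frac12\}$, and extend $F$ by that constant. By (F5), $F$ is a bounded observable with $XF=0$. On all of $H^{-1}$,

$$F\asymp\min(|q|_\kappa^2,1),\qquad|DF\,f|\le CF^{1/2}|f|_\kappa,\qquad|D^2F(f,f)|\le C|f|_\kappa^2.$$

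Also

$$a:=\sum_k|\phi e_k|_\kappa^2\le C\|\phi\|^2\kappa^{-1}\sum_n(\kappa^2+n^2)^{-1}\le C\|\phi\|^2\kappa^{-2}.$$

Let $y=\mathbb E\sup_{t\le T}F(q(t))$. By (1.2) and the Burkholder–Davis–Gundy inequality, $y\le F(q_0)+CTa+C(Tay)^{1/2}$. Absorbing the last term and multiplying by $\kappa$ gives

$$\mathbb E\sup_{t\le T}\min\big(\|q(t)\|_{-1,\kappa}^2,\kappa\big)\le C\big(\|q_0\|_{-1,\kappa}^2+T\|\phi\|^2\kappa^{-1}\big).$$

This proves (4.2) for $s=-1$. For $s>-1$, apply it with $\kappa'\in\{\kappa,2\kappa,4\kappa,\dots\}$, multiply by $(\kappa')^{2+2s}$ and sum, using

$$\sum_{\kappa'}\frac{(\kappa')^{2+2s}}{(\kappa')^2+n^2}\asymp(\kappa^2+n^2)^s.$$

For the last assertion, choose $\kappa_i\to\infty$ so that the right side of (4.2) is at most $\varepsilon4^{-i}$ throughout the family. Let

$$\mathcal C=\{q:\|q\|_{s,\kappa_i}^2\le2^{-i}\text{ for all }i\ge1\}.$$

This set is closed and bounded in $H^s$, with uniformly small Fourier tails, so it is compact. Markov's inequality finishes the proof. ∎

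### 4.2. The enlarged system

**Lemma 4.2.** *Let $\phi_j\to\phi$, and let $\mathcal C\subset H^{-1}$ be compact. The maps*

$$q\mapsto Dz(q)\phi_j,\ \ G(q)\phi_j\in HS(L^2,\ell^2),\qquad q\mapsto L_{\phi_j}z(q),\ \ L_{\phi_j}\omega(q)\in\ell^2$$

*are bounded and Lipschitz on $\mathcal C$, uniformly in $j$. They converge uniformly on $\mathcal C$ to the corresponding maps for $\phi$. Here $L_\phi$ acts componentwise.*

*Proof.* We regard all Hilbert spaces as real. If $\mathcal H$ is a separable Hilbert space and $\Gamma:L^1\to\mathcal H$ is bounded, then

$$\|\Gamma\|_{HS(L^2,\mathcal H)}\le\|\Gamma\|_{L^1\to\mathcal H}. \tag{4.3}$$

Indeed, the coordinates of $\Gamma f$ are $\int g_nf$ with $g_n\in L^\infty$. Testing against a countable dense set of finitely supported unit vectors gives $\sum_n g_n(x)^2\le\|\Gamma\|^2$ almost everywhere. Integrating in $x$ gives (4.3).

Next let $B:H^{-1}\times L^1\to\ell^2$ be bounded and bilinear, and let $\psi,\psi'$ be bounded on $L^2$. For a unit vector $c\in\ell^2$, apply (4.3) to the map $g\mapsto\langle c,B(\cdot,g)\rangle\in(H^{-1})^*$. The Cauchy–Schwarz inequality then gives

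$$\sum_k|\langle c,B(\psi e_k,\psi'e_k)\rangle|\le\|B\|\,\|\psi\|_{HS(L^2,H^{-1})}\|\psi'\|. \tag{4.4}$$

So the componentwise sum $\sum_kB(\psi e_k,\psi'e_k)$ obeys this bound in $\ell^2$.

Now let $\Gamma$ be $Dz$ or $G$. Both are analytic maps $H^{-1}\to\mathcal L(L^1,\ell^2)$, by (F1) and Theorem D. Thus $\Gamma$ and $B=D\Gamma$ are locally Lipschitz, hence bounded and Lipschitz on $\mathcal C$. The uniform bounds follow from (4.3) and (4.4).

The components of $B$ are Hessians, hence symmetric. So (4.4) with $\psi=\phi_j-\phi$ and $\psi'=\phi_j+\phi$ gives the convergence of the trace terms.

Finally, $\phi_j^*\to\phi^*$ on each Fourier mode, and hence strongly. Therefore $\|\Gamma(q)(\phi_j-\phi)\|_{HS}=\|(\phi_j-\phi)^*\Gamma(q)^*\|_{HS}\to0$. The convergence is uniform because $\Gamma(\mathcal C)$ is compact in $HS(L^2,\ell^2)$. ∎

Let $q$ be a $\delta$-process. Define the clock $c_\delta(t)=\delta\lfloor t/\delta\rfloor$ for $\delta>0$, and $c_0(t)=t$. By (2.1), the mean of $q(t)$ is $m(t)=m(q_0)+\langle W(t),\phi^*1\rangle$. Set

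$$\theta_n(t)=\omega_n(q(t))-\omega_n(q_0),\qquad\Theta(t)=\int_{(0,t]}\theta\,dc_\delta.$$

Define diagonal unitary operators on $\ell^2$ by

$$R_n(t)=\exp i\Big(\omega_n(q_0)c_\delta(t)+12\pi n\int_{(0,t]}m\,dc_\delta\Big),\qquad U_n(t)=R_n(t)e^{i\Theta_n(t)},$$

and put $\zeta(t)=U(t)^{-1}z(q(t))$. Then

$$\begin{aligned}\zeta(t)&=z(q_0)+\int_0^tU^{-1}Dz(q)\phi\,dW+\int_0^tU^{-1}L_\phi z(q)\,dr,\\ \theta(t)&=\int_0^tG(q)\phi\,dW+\int_0^tL_\phi\omega(q)\,dr.\end{aligned} \tag{4.5}$$

For $\delta=0$, these identities follow componentwise from (1.2), (2.1) and the product rule. For $\delta>0$, they follow from Itô's formula between the jumps. At a jump, $m$ and $\omega_n$ are unchanged, while $z_n$ and $U_n$ are multiplied by the same phase.

Paths of $q$ have relatively compact range on bounded intervals. By Lemma 4.2, the integrals in (4.5) therefore converge in $\ell^2$. In particular, $\zeta$ and $\theta$ are continuous $\ell^2$-valued processes.

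### 4.3. Stability

**Proposition 4.3.** *Let $-1\le s<-\frac12$. Suppose $q_0^j\to q_0$ in $H^s$, $\phi_j\to\phi$, and $0\le\delta_j\to0$. Let $q^j$ be a $\delta_j$-process with data $(q_0^j,\phi_j)$. Then $q^j$ converges in $H^s$, locally uniformly in time and in probability. The limit is a solution of (1.1) with continuous $H^s$ paths.*

*Proof.* Fix $T,\varepsilon>0$ and take $\mathcal C$ from Lemma 4.1. Given $j,l$, let $\tau$ be the minimum of $T$ and the first time that $q^j$ or $q^l$ leaves $\mathcal C$. Then $\mathbb P(\tau<T)\le2\varepsilon$. Define

$$\mathcal D(t)=\sup_{r\le t\wedge\tau}\big(\|\zeta^j(r)-\zeta^l(r)\|_{\ell^2}+\|\theta^j(r)-\theta^l(r)\|_{\ell^2}\big).$$

By (4.5) and Lemma 4.2, $\mathbb E\mathcal D(T)^2<\infty$.

Constants below may depend on $T$ and $\mathcal C$, but not on $j,l$. We write $\eta_{jl}$ for any nonnegative random variable, independent of the time $t$, with $\mathbb E\eta_{jl}^2\to0$ as $j,l\to\infty$.

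*Step 1: the phases.* Let $\bar\theta=\theta^l(\cdot\wedge\tau)$. By (4.5),

$$\mathbb E\|\bar\theta(r)-\bar\theta(r')\|^2\le C|r-r'|,\qquad\mathbb E\sup_r\|\bar\theta(r)\|^2\le C.$$

For $0<\delta\le1$,

$$\sup_{t\le T}\Big\|\int_{(0,t]}\bar\theta\,dc_\delta-\int_0^t\bar\theta\,dr\Big\|\le\sum_{0<k\delta\le T}\int_{(k-1)\delta}^{k\delta}\|\bar\theta(k\delta)-\bar\theta(r)\|\,dr+\delta\sup_r\|\bar\theta(r)\|.$$

The right side is $O(\sqrt\delta)$ in $L^2(\mathbb P)$. Since

$$\Theta^j-\Theta^l=\int(\theta^j-\theta^l)\,dc_{\delta_j}+\int\theta^l\,d(c_{\delta_j}-c_{\delta_l}),$$

we obtain $\|\Theta^j(t)-\Theta^l(t)\|_{\ell^2}\le T\mathcal D(t)+\eta_{jl}$ for $t<\tau$.

The formula for the mean gives $\sup_{t\le T}|m^j-m^l|\le\eta_{jl}$. For each fixed $n$, we have $\omega_n(q_0^j)\to\omega_n(q_0)$, so $R_n^j$ converges uniformly on $[0,T]$ in probability.

Let $\mathcal Y$ be a fixed compact subset of $\ell^2$ or of $HS(L^2,\ell^2)$. Its elements have uniformly small tails in $n$. By bounded convergence,

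$$\sup_{t\le T}\sup_{y\in\mathcal Y}\|(R^j(t)-R^l(t))y\|\le\eta_{jl}.$$

Hence, for $t<\tau$,

$$\sup_{y\in\mathcal Y}\big\|\big(U^j(t)^{\pm1}-U^l(t)^{\pm1}\big)y\big\|\le C\mathcal D(t)+\eta_{jl}. \tag{4.6}$$

*Step 2: Gronwall's inequality.* Apply (4.6) with $\mathcal Y=z(\mathcal C)$. Since $\Psi$ is Lipschitz on this compact set,

$$\|q^j(t)-q^l(t)\|_{H^{-1}}\le C\mathcal D(t)+\eta_{jl},\qquad t<\tau. \tag{4.7}$$

Now use Lemma 4.2, (4.7), and (4.6) with $\mathcal Y=Dz(\mathcal C)\phi$ and $\mathcal Y=L_\phi z(\mathcal C)$. For $t<\tau$, each of the four integrands in (4.5) differs between $j$ and $l$ by at most $C\mathcal D(t)+\eta_{jl}$. Doob's inequality and the Itô isometry give

$$\mathbb E\mathcal D(t)^2\le o(1)+C\int_0^t\mathbb E\mathcal D(r)^2\,dr.$$

Thus $\mathbb E\mathcal D(T)^2\to0$.

On $\mathcal C$, the identity map from $H^{-1}$ to $H^s$ is uniformly continuous. Since $T$ and $\varepsilon$ are arbitrary, (4.7) shows that $(q^j)$ is Cauchy in probability in $H^s$, locally uniformly in time. Let $q$ be its limit, which is adapted.

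*Step 3: the limit is a solution.* Pass to an almost surely convergent subsequence. Almost surely, the union of the ranges of the $q^j$ on $[0,T]$ is then relatively compact in $H^{-1}$. As $r\to0$, $S(r)$ tends to the identity uniformly on compact sets. Therefore the jumps of $q^j$ tend to zero, and $q$ is continuous in $H^{-1}$.

By Lemma 4.1, $q([0,T])$ almost surely lies in a compact subset of $H^s$. So $q$ is also continuous in $H^s$.

Let $F$ be an observable. By the same compactness, the term (4.1), or $\int_0^tXF(q^j)\,dr$ when $\delta_j=0$, converges to $\int_0^tXF(q)\,dr$. Also $L_{\phi_j}F(q^j)\to L_\phi F(q)$ and $DF(q^j)\phi_j\to DF(q)\phi$, uniformly on $[0,T]$. The stochastic integrals therefore converge in probability, and (1.2) follows. ∎

*Proof of Theorem A.* Taking $\delta_j>0$ in Proposition 4.3 gives existence and the convergence of the splitting scheme. Applying it to a sequence that alternates between two solutions gives uniqueness. Taking $\delta_j=0$ gives (ii).

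For bounded continuous $g$, let $P_rg(q_0)=\mathbb Eg(q(r))$. By (ii), this is jointly continuous in $(r,q_0)$, which gives the Feller property.

For dyadic $t,r$ and large $j$, the $2^{-j}$-process satisfies $\mathbb E[g(q^j(t+r))\mid\mathcal F_t]=P_r^jg(q^j(t))$, where $P^j$ is its own transition operator. Proposition 4.3 shows that $P_r^jg(x_j)\to P_rg(x)$ whenever $x_j\to x$. Passing to the limit gives the Markov property at dyadic times. Continuity extends it to all times. ∎

## 5. Proof of Theorem B

We use Nelson's hypercontractivity theorem [Nel] in the following form. If $0<v<v'$, $1<p<p'$ and $(p'-1)/(p-1)\le v'/v$, then

$$\big\|\mathbb E[f(W(v))\mid W(v')]\big\|_{L^{p'}}\le\|f(W(v))\|_{L^p}. \tag{5.1}$$

Consider the $\delta$-process $q^\delta$ with $\delta=t/N$. Put $v_k=\sigma^2k\delta$ and $p_k=1+(p-1)k/N$.

By the Cameron–Martin formula, $q^\delta(\delta-)=q_0+\sigma W(\delta)$ has a density with respect to $\mu_{v_1}$. Its $L^{p_1}$ norm is

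$$\exp\Big(\frac{(p_1-1)\|q_0\|_{L^2}^2}{2v_1}\Big)=\exp\Big(\frac{(p-1)\|q_0\|_{L^2}^2}{2\sigma^2t}\Big)=:C_p.$$

By (F2), each KdV step is a bijection preserving $\mu_{v_k}$. It therefore preserves all $L^p$ norms of densities.

Each noise step takes a law $f\mu_{v_k}$ to a law $f'\mu_{v_{k+1}}$, where

$$f'(W(v_{k+1}))=\mathbb E[f(W(v_k))\mid W(v_{k+1})].$$

By (5.1), $\|f'\|_{p_{k+1}}\le\|f\|_{p_k}$. Inductively, the density of $q^\delta(t)$ with respect to $\mu_{\sigma^2t}$ has $L^p$ norm at most $C_p$.

Let $N\to\infty$ and use Theorem A(iii). For every bounded continuous $g$,

$$|\mathbb Eg(q(t))|\le C_p\|g\|_{L^{p/(p-1)}(\mu_{\sigma^2t})}.$$

Duality gives the density $f_t$ and its bound.

By Jensen's inequality, $\int f_t\log f_t\,d\mu_{\sigma^2t}\le\frac p{p-1}\log\|f_t\|_p$. Letting $p\downarrow1$ bounds the relative entropy by $\|q_0\|_{L^2}^2/(2\sigma^2t)$. Pinsker's inequality gives the last assertion. ∎

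## 6. Proof of Theorem C

Let $\mathbf e_n$ be the unit vectors of $\ell^2$. For $N\ge2$ and $w\in\mathbb C^2$, let $f_N(w)$ be the first Fourier coefficient of the smooth function $\Psi(w_1\mathbf e_N+w_2\mathbf e_{N+1})$.

By translation equivariance, the only monomial of degree at most two that can occur in $f_N$ is $\bar w_1w_2$. Since $\Psi:\ell^2\to H_0^{-1}$ is analytic at $0$,

$$f_N(w)=\gamma_N\bar w_1w_2+O(|w|^3),\qquad\text{uniformly in }N. \tag{6.1}$$

To find $\gamma_N$, compare quadratic terms in the KdV equation

$$\partial_t\widehat q(1)=i(2\pi)^3\widehat q(1)+6\pi i\,\widehat{q^2}(1).$$

By (F1), the quadratic part of $\widehat{q^2}(1)$ is $4\pi N(N+1)\bar w_1w_2$. Thus

$$(2\pi)^3\big((N+1)^3-N^3-1\big)\gamma_N=24\pi^2N(N+1),$$

and $\gamma_N=1/\pi$.

Fix a small $\varepsilon>0$. Let $q^N$ be the solution with datum $q_0^N=\Psi(\varepsilon\mathbf e_N+\varepsilon\mathbf e_{N+1})$. These data are smooth and bounded in $H^{-1}$, so a subsequence converges in every $H^s$ with $s<-1$.

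By Lemmas 3.1–3.3, $\omega_n(q_0^N)=(2\pi n)^3+O(n)$ uniformly in $N$. Therefore

$$t_N:=\frac{\pi}{\omega_{N+1}(q_0^N)-\omega_N(q_0^N)}$$

is positive for large $N$ and tends to zero.

For small $\varepsilon$, the integrands in (4.5) are bounded as long as $\|z(q)\|=\|\zeta\|\le2\varepsilon$, and $\Psi$ is Lipschitz on that ball. Stopping at the exit from the ball shows that

$$\sup_{t\le t_N}\big(\|\zeta^N(t)-\zeta^N(0)\|+\|\theta^N(t)\|\big)\to0\quad\text{in probability}.$$

It follows that, in probability,

$$z(q^N(t_N))-U^N(t_N)z(q_0^N)\to0,\qquad \overline{U^N_N(t_N)}\,U^N_{N+1}(t_N)\to-1.$$

By (6.1),

$$\widehat{q^N}(t_N,1)-\widehat{q^N}(0,1)=-\frac{2\varepsilon^2}{\pi}+O(\varepsilon^3)+o(1),$$

where $o(1)$ tends to zero in probability. For small fixed $\varepsilon$, this increment stays away from zero although $t_N\to0$. Hence no subsequence is tight in $C([0,T];\mathbb C)$. ∎

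## References

[BNVW] Z. Brzeźniak, J. van Neerven, M. Veraar, L. Weis, *Itô's formula in UMD Banach spaces and regularity of solutions of the Zakai equation*, J. Differential Equations 245 (2008).

[CCT] M. Christ, J. Colliander, T. Tao, *Asymptotics, frequency modulation, and low regularity ill-posedness for canonical defocusing equations*, Amer. J. Math. 125 (2003).

[DDT] A. de Bouard, A. Debussche, Y. Tsutsumi, *Periodic solutions of the Korteweg–de Vries equation driven by white noise*, SIAM J. Math. Anal. 36 (2004).

[GMR] N. Glatt-Holtz, V. Martinez, G. Richards, *On the long-time statistical behavior of smooth solutions of the weakly damped, stochastically-driven KdV equation*, arXiv:2103.12942.

[GOSW] D. Greco, T. Oh, P. Sosoe, Y. Wang, *Normal form approach to unconditional well-posedness of the periodic stochastic Korteweg–de Vries equation with an additive noise*, arXiv:2610.29935.

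[KK] E. Korotyaev, S. Kuksin, *KdV Hamiltonian as a function of actions*, J. Dyn. Control Syst. 22 (2016).

[KM] T. Kappeler, J.-C. Molnar, *On the wellposedness of the KdV/KdV2 equations and their frequency maps*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018); arXiv:1605.06690.

[KMT] T. Kappeler, C. Möhr, P. Topalov, *Birkhoff coordinates for KdV on phase spaces of distributions*, Selecta Math. 11 (2005).

[KP] T. Kappeler, J. Pöschel, *KdV & KAM*, Springer, 2003.

[KT] T. Kappeler, P. Topalov, *Global wellposedness of KdV in $H^{-1}(\mathbb T,\mathbb R)$*, Duke Math. J. 135 (2006).

[KuP] S. Kuksin, A. Piatnitski, *Khasminskii–Whitham averaging for randomly perturbed KdV equation*, J. Math. Pures Appl. 89 (2008).

[KV] R. Killip, M. Vişan, *KdV is well-posed in $H^{-1}$*, Ann. of Math. 190 (2019).

[KVZ] R. Killip, M. Vişan, X. Zhang, *Low regularity conservation laws for integrable PDE*, Geom. Funct. Anal. 28 (2018).

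[MO] V. Marchenko, I. Ostrovskii, *A characterization of the spectrum of Hill's operator*, Mat. Sb. 97 (1975).

[Mol] L. Molinet, *Sharp ill-posedness results for the KdV and mKdV equations on the torus*, Adv. Math. 230 (2012).

[Nel] E. Nelson, *The free Markoff field*, J. Funct. Anal. 12 (1973).

[Oh1] T. Oh, *Periodic stochastic Korteweg–de Vries equation with additive space-time white noise*, Anal. PDE 2 (2009); arXiv:0904.2819.

[Oh2] T. Oh, *Invariance of the white noise for KdV*, Comm. Math. Phys. 292 (2009).

[OQS] T. Oh, J. Quastel, P. Sosoe, *Global dynamics for the stochastic KdV equation with white noise as initial data*, arXiv:2308.04576.

[QV] J. Quastel, B. Valkó, *KdV preserves white noise*, Comm. Math. Phys. 277 (2008).

[Sh] M. Shan, *Global attractors for the weakly damped forced periodic KdV equation in $H^{-1}$*, arXiv:2611.40485.

[SS] A. Savchuk, A. Shkalikov, *Sturm–Liouville operators with singular potentials*, Math. Notes 66 (1999).
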